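\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Id}{\mathrm{Id}}

\title[Mixed-norm estimates for a restricted $2$-plane transform]{The full range of mixed-norm estimates for the restricted $2$-plane transform of a well-curved quadratic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
To a quadratic surface $(\xi,Q_1(\xi),Q_2(\xi))$ in $\R^{d+2}$, Dendrinos, Mustata and Vitturi attached the operator
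\[ \mathcal{T}f(x,\xi)=\iint_{|s|,|t|\le 1} f(x-s\nabla Q_1(\xi)-t\nabla Q_2(\xi),s,t)\,ds\,dt. \]
They conjectured that for well-curved surfaces it maps $L^p$ to $L^q_\xi(L^r_x)$ whenever $2+d/r\ge (d+2)/p$ and $1/q+1/r\ge 1/p$, except possibly at one point with $r=\infty$. We prove this for every $r<\infty$, every $d\geq 2$ and every well-curved quadratic surface, with both critical faces included. For $r=\infty$ we show that only the trivial estimates hold. The proof has two steps. The first is a Kakeya maximal estimate on $L^{(d+2)/2}$, obtained from a slicing inequality for the quaternionic Monge--Amp\`ere operator. The second removes the $\delta^{-\epsilon}$ loss in that estimate by an analysis of quasi-extremal sets.
\end{abstract}

\maketitle

\section{Introduction}
The $k$-plane transform sends a function on $\R^n$ to its integrals over affine $k$-planes. Its finer mapping properties are expressed by mixed norms, in which the position and the direction of a plane carry different exponents; the basic results are due to S.\@ W.\@ Drury \cite{Drury} and M.\@ Christ \cite{Christ84}. As the exponent of the position grows, these estimates approach bounds for a Kakeya maximal function. In this paper we find all the mixed-norm estimates, in the well-curved case, for a $2$-plane transform with restricted directions. It was introduced by S.\@ Dendrinos, A.\@ Mustata and M.\@ Vitturi \cite{DMV} in connection with Fourier restriction.

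Let $d\ge2$ and $n:=d+2$. Given quadratic forms $Q_1,Q_2$ on $\R^d$, let $\Sigma(Q_1,Q_2)\subset\R^n$ be their joint graph over $[-1,1]^d$. For $u=(s,t)\in\R^2$ put
\[ M(u):=-s\nabla^2Q_1-t\nabla^2Q_2,\qquad P(u):=\det M(u). \]
The planes $\{(x+M(u)\xi,u):u\in\R^2\}$ are normal to the surface, and the operator of \cite{DMV} is
\[ \mathcal{T}f(x,\xi):=\int_{[-1,1]^2}f(x+M(u)\xi,u)\,du,\qquad x\in\R^d,\ \xi\in[-1,1]^d. \]
The question is for which exponents one has
\begin{equation}\label{eq:mixed}
\|\mathcal{T}f\|_{L^q(L^r)}:=\big\|\,\|\mathcal Tf(x,\xi)\|_{L^r_x}\big\|_{L^q_\xi}\lesssim\|f\|_{L^p}
\end{equation}
for all $f$ supported in a fixed set $B(0,C)\times[-1,1]^2$. A ball and a slab show (see \cite[Section 1]{DMV}) that \eqref{eq:mixed} requires
\begin{equation}\label{eq:necessary}
2+\frac dr\ge\frac{d+2}p,\qquad \frac1q+\frac1r\ge\frac1p.
\end{equation}
Both conditions are equalities on the \emph{critical segment} $(p,q)=(p_r,q_r)$, where
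\[ \frac1{p_r}:=\frac{1}{d+2}\Big(2+\frac dr\Big),\qquad \frac1{q_r}:=\frac2{d+2}\Big(1-\frac1r\Big). \]

The surface is called \emph{well-curved} if the affine invariant measure of P.\@ Gressman \cite{Gressman19} does not vanish on it, and \emph{flat} otherwise. By \cite[Theorem 2]{DMV}, it is well-curved exactly when
\begin{equation}\label{cond:M}
P\not\equiv0\text{ and no root of }P\text{ has multiplicity greater than }d/2. \tag{\textbf{M}}
\end{equation}
Here a root is a complex linear factor, taken up to scalars. It is conjectured in \cite{DMV} that for well-curved surfaces \eqref{eq:necessary} is sufficient, except possibly when $p=q=(d+2)/2$ and $r=\infty$. The work closest to this conjecture is the following.
\begin{enumerate}[i)]
\item The main theorem of \cite{DMV} gives \eqref{eq:mixed} for $q=r$ under \eqref{eq:necessary}, provided the first inequality is strict. By interpolation, $q=r$ can be replaced by the condition $r\le 2p$.
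\item Gressman \cite{Gressman23,Gressman24} then characterised, by a semistability condition, the Radon-like transforms with best possible $L^p$-improving. Applied to $\mathcal T$, his results give the strong $L^{(d+4)/4}\to L^{(d+4)/2}$ bound. This settles the part $r\le(d+4)/2$ of the critical segment. We know of no earlier result for general well-curved surfaces beyond that point.
\item For $d=2$, the dimension problem of K.\@ Rogers \cite{Rogers} for Kakeya sets of planes with restricted directions was solved by C.-K.\@ Lai, Y.\@ Pang, R.\@ Sethi and C.\@ Wang \cite{LPSW}, building on H.\@ Wang and J.\@ Zahl \cite{WangZahl}. Their results concern dimension and not maximal functions.
\item For lines, the Kakeya maximal conjecture in $\R^3$ was proved by OpenAI \cite{OpenAI}. The quaternionic Monge--Amp\`ere equation is a key tool in OpenAI's proof of the local smoothing conjecture, for which see the account of X.\@ Wang \cite{XWang}. A recent preprint of P.\@ Lu \cite{Lu} contains the Kakeya maximal estimate for lines in every dimension, with a logarithmic loss.
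\end{enumerate}

\subsection{Main results}
Our main theorem decides \eqref{eq:mixed} for all exponents.
\begin{theorem}[well-curved surfaces]\label{thm:main}
Let $\Sigma(Q_1,Q_2)$ be well-curved and let $1\le p,q,r\le\infty$. If $r<\infty$, then \eqref{eq:mixed} holds if and only if
\[ 2+\frac dr\ge\frac{d+2}p\quad\text{and}\quad\frac1q+\frac1r\ge\frac1p. \]
If $r=\infty$, then \eqref{eq:mixed} holds if and only if $p=\infty$.
\end{theorem}
Thus the conjecture is true for all finite $r$. Its exceptional point has to be enlarged to the whole face $r=\infty$, $p<\infty$, because of a Besicovitch construction.

The positive part comes from a global estimate, in which the symmetry of the matrices plays no role. By a \emph{pencil} we mean any linear map $M:\R^2\to\R^{d\times d}$. We continue to write $P=\det M$, and we set
\[ T_Mf(x,\xi):=\int_{\R^2}f(x+M(u)\xi,u)\,du,\qquad x,\xi\in\R^d. \]
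\begin{theorem}[critical segment]\label{thm:global}
If the pencil $M$ satisfies \eqref{cond:M}, then $T_M$ is bounded from $L^{p_r}(\R^{d+2})$ to $L^{q_r}(\R^d;L^r(\R^d))$ for every $1\le r<\infty$.
\end{theorem}
At $r=\infty$ there is a substitute, which concerns the maximal function
\[ \mathcal K_\delta f(\xi):=\sup_{x\in\R^d}\frac1{|B(x,\delta)|}\int_{B(x,\delta)}T_M|f|(x',\xi)\,dx'. \]
We need it uniformly in the pencil. A \emph{body} will be a compact convex set with non-empty interior that is symmetric about the origin.
\begin{definition}
A pencil is \emph{normalised} if $\sup_R|P|\ge|R|^{d/2}$ for every body $R\subset\R^2$.
\end{definition}
Every pencil satisfying \eqref{cond:M} has a normalised multiple (Lemma \ref{lem:normalise}).
\begin{theorem}[maximal estimate]\label{thm:kakeya}
Let $0<\delta<1/2$ and let $M$ be a normalised pencil with $\|M\|\le1/\delta$. For every $\epsilon>0$ and every $f$ supported in $B(0,1/\delta)$,
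\[ \|\mathcal K_\delta f\|_{L^{(d+2)/2}(B(0,1/\delta))}\le C_{d,\epsilon}\,\delta^{-\epsilon}\|f\|_{L^{(d+2)/2}}. \]
\end{theorem}
\begin{example}
Let $d=2m$ and $M(s,t)=s\,\Id_m\oplus t\,\Id_m$, so that both roots have multiplicity exactly $d/2$. Then $T_M$ is the tensor square of the X-ray transform in $\R^{m+1}$, written in slope coordinates. Theorem \ref{thm:global} therefore contains the scale-invariant mixed-norm estimates for that transform for all $p<m+1$. In particular, any proof of it must have the strength of the Kakeya maximal conjecture.
\end{example}
By adding variables, one deduces estimates for flat surfaces from Theorem \ref{thm:main}.
\begin{theorem}[flat surfaces]\label{thm:flat}
Suppose that $P\not\equiv0$ has a root $\theta$ of multiplicity $m_*>d/2$. Then \eqref{eq:mixed} holds whenever $r<\infty$ and
\[ 1+\frac{m_*}r\ge\frac{m_*+1}p,\qquad\frac1q+\frac1r\ge\frac1p. \]
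The first inequality is necessary when $1/q+1/r=1/p$. It is necessary for every $q$ if $\dim\ker M(v)=m_*$ at the non-zero points $v$ of $\ker\theta$.

If $P\equiv0$, then \eqref{eq:mixed} fails whenever $1/q+1/r=1/p$ and $q<\infty$.
\end{theorem}
For $q=r$ this includes the endpoint left out of \cite[Theorem 3]{DMV}. We do not determine the range for every flat surface away from the face $1/q+1/r=1/p$, and we do not treat non-quadratic surfaces.

The idea of attacking Kakeya-type problems with the quaternionic Monge--Amp\`ere operator on $(\R^3)^n$ belongs to the work in iv). We use no theorem from that work, and we prove the few facts of potential theory that we need. The proof of Theorem \ref{thm:kakeya} encodes a set by a plurisubharmonic function and dilates it until all the planes pass near the origin. This is analogous to the degeneration used over finite fields by J.\@ Ellenberg and D.\@ Erman \cite{EE}. The main new ingredients are a slicing inequality along the planes of an arbitrary pencil, which allows complex and repeated roots, and the passage from Theorem \ref{thm:kakeya} to Theorem \ref{thm:global}. The latter draws on Christ's method of refinements and his study of quasi-extremals \cite{Christ98,ChristQ}.

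\subsection{Structure of the paper}
Section \ref{sec:app} gives an application to the overlap of slabs. Section \ref{sec:pencils} collects elementary facts on pencils, and Section \ref{sec:psh} develops the potential theory. The slicing inequality is proved in Section \ref{sec:slicing} and Theorem \ref{thm:kakeya} in Section \ref{sec:kakeya}. In Section \ref{sec:main} we deduce Theorem \ref{thm:global} and the positive part of Theorem \ref{thm:main}, using two sublevel set estimates from Section \ref{sec:sublevel}. Section \ref{sec:flat} contains the proof of Theorem \ref{thm:flat} and the counterexample for $r=\infty$.

\subsection*{Notation}
All sets are Borel. We write $\mathcal N_\delta(E)$ for the $\delta$-neighbourhood of $E$ in $\R^n$, and $a_-:=\max(-a,0)$. The relations $\lesssim$ and $\sim$ have their usual meaning. For $K\ge2$, the symbol $K^{O(1)}$ stands for $K^C$ with some constant $C$, and likewise $K^{-O(1)}$ and $\delta^{\pm O(1)}$. Dilates of a centrally symmetric set are taken about its centre. We write $M(R)\Xi$ for $\{M(u)\eta:u\in R,\ \eta\in\Xi\}$.

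\section{Applications}\label{sec:app}
The motivation in \cite{DMV} for studying $\mathcal T$ is that wave packets for $\Sigma(Q_1,Q_2)$ live, after rescaling, on the slabs
\[ S_\delta(x,\xi):=\{(y,u)\in\R^d\times[-1,1]^2:|y-x-M(u)\xi|<\delta\}. \]
\begin{corollary}[Kakeya-type estimate]
Let $\Sigma(Q_1,Q_2)$ be well-curved, let $x_j\in\R^d$, and let the points $\xi_j\in[-1,1]^d$ be $\delta$-separated. Then for every $\epsilon>0$
\[ \Big\|\sum_ja_j\one_{S_\delta(x_j,\xi_j)}\Big\|_{L^{(d+2)/d}}\lesssim_\epsilon\delta^{-\epsilon}\Big(\delta^d\sum_j|a_j|^{(d+2)/d}\Big)^{d/(d+2)}. \]
\end{corollary}
\begin{proof}
Each slab meets $O(1)$ unit cubes of a grid, so by translation we may assume that all slabs lie in a fixed ball. For any $f$ supported in that ball,
\[ \int_{S_\delta(x_j,\xi_j)}|f|\lesssim\int_{B(\xi_j,\delta/2)}\mathcal K_{C\delta}f. \]
The balls on the right are disjoint. The claim follows by duality from H\"older's inequality and Theorem \ref{thm:kakeya}.
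\end{proof}
Interpolating with the trivial $L^\infty$ bound recovers the $L^{(d+4)/d}$ estimate of \cite[Corollary 2]{DMV}. For a maximal family of directions, the corollary shows that the union of the slabs has measure $\gtrsim_\epsilon\delta^\epsilon$. The bound obtained in \cite{DMV} is $\delta^{d/2}$.

\section{Pencils and convex bodies}\label{sec:pencils}
We use two elementary facts. First, for complex linear forms $\theta_1,\dots,\theta_d$ on $\R^k$ and a body $R\subset\R^k$,
\begin{equation}\label{eq:product}
\sup_R\Big|\prod_j\theta_j\Big|\sim_{d,k}\prod_j\sup_R|\theta_j|.
\end{equation}
John's theorem reduces this to the unit ball, where it follows by compactness. Second, if $Q,Q'\subset\R^k$ are translates of bodies, then
\begin{equation}\label{eq:engulf}
|Q\cap Q'|\ge\kappa|Q'|>0\quad\Longrightarrow\quad Q'\subset(C_k/\kappa)\,Q.
\end{equation}
Indeed, in each direction the thinnest slab containing $Q$ captures a proportion $\kappa$ of $Q'$. Hence the width of $Q'$ is at most $O(1/\kappa)$ times that of $Q$.

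\begin{lemma}\label{lem:normalise}
If $M$ satisfies \eqref{cond:M}, then $\sup_R|P|\gtrsim_M|R|^{d/2}$ for all bodies $R\subset\R^2$.
\end{lemma}
\begin{proof}
We may take $R$ to be an ellipse with semi-axes $a\ge b$ and major direction $e$. Every root satisfies $\sup_R|\theta|\gtrsim b$. All but at most one of the distinct roots satisfy $|\theta(e)|\gtrsim1$, and hence $\sup_R|\theta|\gtrsim a$. By \eqref{eq:product} and \eqref{cond:M}, $\sup_R|P|\gtrsim(ab)^{d/2}$.
\end{proof}
Multiplying $M$ by a constant only rescales $\xi$, so under \eqref{cond:M} we can assume that $M$ is normalised. More generally, for $g,g'\in GL(\R^d)$ and $\gamma\in GL(\R^2)$, the substitution $(x,y,\xi,u)\to(gx,gy,g'\xi,\gamma u)$ replaces $M$ by
\begin{equation}\label{eq:change}
M'(u):=g^{-1}M(\gamma u)g'.
\end{equation}
If the three maps preserve volume and $M$ is normalised, then so is $M'$.

\begin{lemma}\label{lem:rescale}
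Let $R$ be the image of the unit disc under $\gamma\in GL(\R^2)$, and let $\mu:=\sup_R|P|>0$. There are $g,g'$ with $|\det g|=\mu|\det g'|$ such that the pencil \eqref{eq:change} satisfies $\|M'\|\lesssim_d1$. The norms of $g,g'$ and their inverses are at most $(2+\|M\circ\gamma\|+1/\mu)^{O_d(1)}$.
\end{lemma}
\begin{proof}
Choose an orthonormal basis $v,v'$ of $\R^2$ with $|P(\gamma v)|=\mu$. Put $A:=M(\gamma v)$ and $J:=A^{-1}M(\gamma v')$. Then $|\det(s\,\Id+tJ)|\le1$ on the unit disc, so the eigenvalues of $J$ are bounded by some $\rho=\rho(d)\ge1$. Schur's triangular form gives $\|J^k\|\lesssim(1+k)^d\rho^k(1+\|J\|)^d$. Define a positive definite $h$ by
\[ |h\xi|^2=\sum_{k\ge0}(2\rho)^{-2k}|J^k\xi|^2. \]
Then $\|h^{-1}\|\le1$, $\|h\|\lesssim(1+\|J\|)^d$ and $\|hJh^{-1}\|\le2\rho$. Take $g=Ah^{-1}$ and $g'=h^{-1}$, so that $M'(sv+tv')=s\,\Id+t\,hJh^{-1}$.
\end{proof}

\section{Quaternionic plurisubharmonic functions}\label{sec:psh}
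The theory in this section is that of S.\@ Alesker \cite{Alesker}, in the exterior algebra form of D.\@ Wan and W.\@ Wang \cite{WanWang}, restricted to functions of the imaginary parts of the variables.

\subsection{The mixed determinant}
Let $\HH$ be the quaternions, with units $\mathbf i,\mathbf j,\mathbf k$. Scalars act on the column vectors of $\HH^m$ from the right. In particular $\HH^m$ is a complex vector space with basis $e_1,e_1\mathbf j,\dots,e_m,e_m\mathbf j$. To a quaternionic Hermitian matrix $A$, with entries $A_{kl}=S_{kl}+\mathbf jU_{kl}$ where $S_{kl},U_{kl}\in\C$, attach
\[ \omega(A):=\sum_{k,l}\Big(S_{kl}\,e_k\wedge e_l\mathbf j+\tfrac12U_{kl}\,e_k\mathbf j\wedge e_l\mathbf j+\tfrac12\overline{U_{kl}}\,e_k\wedge e_l\Big)\in\textstyle\bigwedge^2_{\C}\HH^m. \]
This map is real-linear. Writing $a_k=\alpha_k+\mathbf j\beta_k$, one checks that $\omega(aa^*)=a\wedge a\mathbf j$ for $a\in\HH^m$. The mixed Moore determinant is the symmetric multilinear form defined by
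\[ \omega(A_1)\wedge\dots\wedge\omega(A_m)=m!\,\D(A_1,\dots,A_m)\;e_1\wedge e_1\mathbf j\wedge\dots\wedge e_m\wedge e_m\mathbf j. \]
We write $A[k]$ for an argument repeated $k$ times, and $\det A:=\D(A[m])$. For diagonal $A$ this is the product of the entries.

The product $a_1\wedge a_1\mathbf j\wedge\dots\wedge a_m\wedge a_m\mathbf j$ is unchanged by $a_k\to a_k+a_lh$, where $l\ne k$ and $h\in\HH$. It is multiplied by $|h|^2$ under $a_k\to a_kh$. Gaussian elimination therefore gives $\D(a_1a_1^*,\dots,a_ma_m^*)\ge0$. By the spectral theorem, $\D$ is real, and on positive semidefinite matrices it is non-negative and increasing in each argument. Moreover, a positive semidefinite $A$ with $\det A>0$ is positive definite. Directly from the definition, for real $g$,
\[ \D(g^\top A_1g,\dots,g^\top A_mg)=(\det g)^2\,\D(A_1,\dots,A_m). \]
If $m=d+2$ and $A'$ is the lower right $2\times2$ block of $A$, then also
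\begin{equation}\label{eq:block}
\D\big((\Id_d\oplus0)[d],A[2]\big)=\tbinom{m}{2}^{-1}\det A'.
\end{equation}

\subsection{The Hessian}
Let $\K:=\operatorname{Im}\HH\cong\R^3$. We regard $\R^m$ as a subset of $\K^m$ through $x\mapsto x\mathbf i$. If $(\varepsilon_\alpha)$ is a real orthonormal basis of $\K^m$, the Hessian of a real function $\varphi$ on $\K^m$ is the Hermitian matrix
\[ H\varphi:=\sum_{\alpha,\beta}\partial_\alpha\partial_\beta\varphi\;\varepsilon_\alpha\varepsilon_\beta^*. \]
If $\varphi$ depends only on $z_l$, then $H\varphi=(\Delta\varphi)\,e_le_l^*$. For $\zeta\in\HH^m$, the number $\zeta^*H\varphi(z)\zeta$ is the Laplacian at $h=0$ of the function $h\mapsto\varphi(z+\operatorname{Im}(\zeta h))$ on $\HH\cong\R^4$.

A continuous $\varphi$ is \emph{plurisubharmonic} (psh) if all these functions of $h$ are subharmonic. For smooth $\varphi$ this means $H\varphi\ge0$. The property is local and is preserved by averages of translates and by continuous suprema. Taking $\zeta=e_l$ shows that psh functions are subharmonic.

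Real matrices $g$ act on $\K^m$. We have
\[ H(\varphi\circ g)=g^\top(H\varphi\circ g)g,\qquad H(F\circ\varphi)=F'(\varphi)H\varphi+F''(\varphi)\nabla\varphi\,(\nabla\varphi)^*, \]
the first identity also for rectangular $g$. An invertible $g$ multiplies volume in $\K^m$ by $|\det g|^3$. Hence
\begin{equation}\label{eq:scaling}
\int_{g^{-1}Z}\det H(\varphi\circ g)=|\det g|^{-1}\int_Z\det H\varphi.
\end{equation}
So the mass $\int\det H\varphi$ scales like Lebesgue measure on $\R^m$, and it is invariant under $\varphi\mapsto\sigma^{-1}\varphi(\cdot/\sigma)$. This is the reason for using three real dimensions in each variable.

Let $\Theta=(H\varphi_2,\dots,H\varphi_m)$ with the $\varphi_l$ smooth. For smooth $\eta,\psi$, one of them compactly supported, we claim that
\begin{equation}\label{eq:parts}
\int\eta\,\D(H\psi,\Theta)=\int\psi\,\D(H\eta,\Theta).
\end{equation}
Diagonalising the real Hessian gives $\omega(H\psi)=\sum\partial_\alpha\partial_\beta\psi\;\varepsilon_\alpha\wedge\varepsilon_\beta\mathbf j$. Thus $m!\,\D(H\psi,\Theta)=\sum c^{\alpha\beta}\partial_\alpha\partial_\beta\psi$, where $c^{\alpha\beta}$ is the coefficient of
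\[ \varepsilon_\alpha\wedge\varepsilon_\beta\mathbf j\wedge\omega(H\varphi_2)\wedge\dots\wedge\omega(H\varphi_m). \]
Third derivatives are symmetric and the wedge product is alternating, so $\sum_\alpha\partial_\alpha c^{\alpha\beta}=0$ and $\sum_\beta\partial_\beta c^{\alpha\beta}=0$. Two integrations by parts now give \eqref{eq:parts}. Taking $\psi=1$ and telescoping, we obtain for smooth functions
\begin{equation}\label{eq:stokes}
\int(\det H\varphi-\det H\varphi')=0\quad\text{if $\varphi-\varphi'$ has compact support.}
\end{equation}

The next lemma contains the analogues of the inequalities of Z.\@ B\l ocki \cite{Blocki} and of Chern, Levine and Nirenberg.
\begin{lemma}\label{lem:blocki}
Let $\varphi,\psi$ be smooth psh functions on $\K^m$.
\begin{enumerate}[(i)]
\item If $Z:=\{\varphi\le0\}$ is compact and $1\le k\le m$, then
\[ \int\varphi_-^k\,\D(H\psi[k],H\varphi[m-k])\le k!\,(\operatorname{osc}_Z\psi)^k\int_{\{\varphi<0\}}\det H\varphi. \]
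\item If $m=2$, then $\int_{B(0,2)}\det H\varphi\lesssim\|\varphi\|_\infty^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), we may assume $-1\le\psi\le0$ on $Z$. Put $\Theta=(H\psi[k-1],H\varphi[m-k])$. Let $F$ be smooth, convex and zero on $[0,\infty)$, with $|F'(a)|\le k|a|^{k-1}$. By \eqref{eq:parts} and the signs of $\psi$ and $F''$,
\[ \int F(\varphi)\,\D(H\psi,\Theta)\le\int\psi F'(\varphi)\,\D(H\varphi,\Theta)\le k\int_{\{\varphi<0\}}\varphi_-^{k-1}\,\D(H\varphi,\Theta). \]
Let $F(a)\to a_-^k$ and iterate.

For (ii), take non-negative cutoffs $\eta_1,\eta_2$ with $\eta_1=1$ on $B(0,2)$ and $\eta_2=1$ on the support of $\eta_1$. Since $\pm H\eta_1\le C\eta_2\Id$, two uses of \eqref{eq:parts} give
\[ \int\eta_1\det H\varphi\lesssim\|\varphi\|_\infty\int\eta_2\,\D(\Id,H\varphi)\lesssim\|\varphi\|_\infty^2. \qedhere \]
\end{proof}

\subsection{The potential of a set}
We use the envelope construction of E.\@ Bedford and B.\@ A.\@ Taylor \cite{BT}.
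\begin{lemma}\label{lem:envelope}
Let $0<\delta,\sigma<1/2$ and let $E\subset B(0,1/\delta)\subset\R^n$ be non-empty. There is a smooth psh function $\varphi$ on $\K^n$, equal to $-1$ at all points of $\K^n$ within distance $\delta$ of $E$, such that
\[ -\frac{C}{\delta|z|}\le\varphi(z)\le0,\qquad\int_{\{\varphi<-\sigma\}}\det H\varphi\le C|\mathcal N_\delta(E)|. \]
The constant $C$ depends only on $n$.
\end{lemma}
\begin{proof}
Choose a smooth $\rho:\K^n\to[-1,0]$ that equals $-1$ within distance $2\delta$ of $E$, vanishes beyond distance $4\delta$, and has $|\nabla^2\rho|\lesssim\delta^{-2}$. Its support has volume $\lesssim\delta^{2n}|\mathcal N_\delta(E)|$. Let $\varphi_0$ be the supremum of all continuous psh functions $\psi\le\rho$. Since $-1/|z|$ is subharmonic in $\R^3$, one competitor is
\[ \max\big(-1,-2/(\delta|z_1|),\dots,-2/(\delta|z_n|)\big). \]

If $\psi$ is a competitor and $h\in\K^n$, then so is $\psi(\cdot+h)-\|\nabla\rho\|_\infty|h|$. Therefore $\varphi_0$ is Lipschitz and psh. Next, $\frac12(\varphi_0(\cdot+h)+\varphi_0(\cdot-h))-C\delta^{-2}|h|^2$ is a competitor, so $\nabla^2\varphi_0\le C\delta^{-2}$ as a distribution. Together with $\Delta\varphi_0\ge0$, this gives $\varphi_0\in C^{1,1}$ and $|\nabla^2\varphi_0|\lesssim\delta^{-2}$. By the maximum principle, $\varphi_0<0$ everywhere.

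At almost every $z_0$, the function $\varphi_0$ has a second order Taylor polynomial $\pi$, and $H\pi\ge0$. Suppose that $z_0\notin\operatorname{supp}\rho$ and $\det H\pi>0$. For small $\kappa>0$ the polynomial $\pi-\kappa|z-z_0|^2+\kappa a^2/2$ is psh. For small $a$ it is negative on $B(z_0,a)$, smaller than $\varphi_0$ near the boundary of this ball, and larger than $\varphi_0$ at $z_0$. Taking its maximum with $\varphi_0$ inside the ball produces a larger competitor, which is absurd. So $\det H\varphi_0=0$ almost everywhere outside $\operatorname{supp}\rho$, and
\[ \int\det H\varphi_0\lesssim\delta^{-2n}|\operatorname{supp}\rho|\lesssim|\mathcal N_\delta(E)|. \]

Let $\varphi$ be a radial mollification of $\varphi_0$ at a small scale. Then $\varphi_0\le\varphi\le0$, so $\{\varphi<-\sigma\}$ lies in a fixed ball. As the scale tends to zero, $H\varphi\to H\varphi_0$ boundedly and almost everywhere. Dominated convergence completes the proof.
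\end{proof}

\section{A slicing inequality}\label{sec:slicing}
We write points of $\K^n$ as $(y,w)\in\K^d\times\K^2$. For $\xi\in\R^d$ put
\[ M(w)\xi:=w_1M(1,0)\xi+w_2M(0,1)\xi\in\K^d. \]
The map $w\mapsto(M(w)\xi,w)$ is given by a real matrix, so psh functions remain psh on translates of its image. For a unit vector $e\in\K$ let $w_e:=(\langle w_1,e\rangle,\langle w_2,e\rangle)\in\R^2$. For a polynomial $F$ on $\R^2$ let
\[ \|F\|_w:=\max_{|e|=1}|F(w_e)|. \]

In $\R^n$, the planes through the origin foliate the region $|P(u)|\sim1$ with Jacobian $\sim1$, and Fubini's theorem applies. The following proposition is the corresponding statement for Monge--Amp\`ere mass.
\begin{proposition}\label{prop:slicing}
Let $C_0\ge1$ and $0<\epsilon<1$. There are $c,C>0$, depending only on $d,C_0,\epsilon$, with the following property. Let $\|M\|\le C_0$ and
\[ \mathcal W:=\{w\in\K^2:|w|\le C_0,\ \|P\|_w\ge1/C_0\}. \]
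Let $X:\R^d\to\K^d$ be smooth with $\|X\|_{C^2}\le c$, and let $\mathcal E\subset\K^d$ be a body with $B(0,\varrho)\subset\mathcal E\subset B(0,c)$. Let $\Phi$ be smooth and psh on $\K^n$ with $\{\Phi\le0\}$ compact, and put $\Phi_{\xi,b}(w):=\Phi(X(\xi)+b+M(w)\xi,w)$. Then
\[ \int_{|\xi|\le c}\frac1{|\mathcal E|}\int_{\mathcal E}\int_{\mathcal W}(\Phi_{\xi,b})_-^d\det H\Phi_{\xi,b}\,dw\,db\,d\xi\le C\varrho^{-d\epsilon}\int_{\{\Phi<0\}}\det H\Phi. \]
\end{proposition}
We will apply Lemma \ref{lem:blocki}(i) with a bounded psh function whose Hessian is very large transversally to the planes. We first construct it on a single fibre $w=\text{const}$.

\subsection{The linear model}
\begin{lemma}\label{lem:basis}
Suppose that $\|P\|_w>0$, and let $W$ be the real orthogonal complement of $M(w)\R^d$ in $\K^d$. Then $W$ has a real basis $a_1,b_1,\dots,a_d,b_d$ such that $a_1,\dots,a_d$ is an $\HH$-basis of $\HH^d$ and
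\[ b_j-a_jI_j\in a_1\HH+\dots+a_{j-1}\HH \]
for some unit vectors $I_j\in\K$.
\end{lemma}
\begin{proof}
Some $M(w_e)$ is invertible, so $\dim W=2d$. We first find a unit $I\in\K$ with
\begin{equation}\label{eq:transverse}
W\oplus WI=\HH^d.
\end{equation}
The polynomial $e\mapsto P(w_e)$, extended to $\C^3$, is a product of non-zero linear forms. It therefore does not vanish identically on the irreducible cone $\{v\cdot v=0\}$. Hence there are orthonormal $e,e'\in\K$ with $P(w_e+iw_{e'})\ne0$. Let $I=ee'$, so that $eI=-e'$ and $e'I=e$.

Suppose that $a$ and $aI$ both lie in $W$. Since $aI$ is purely imaginary, $a=\alpha e+\beta e'$ with $\alpha,\beta\in\R^d$. The orthogonality conditions are
\[ \alpha^\top M(w_e)+\beta^\top M(w_{e'})=0,\qquad\beta^\top M(w_e)-\alpha^\top M(w_{e'})=0. \]
Together they say $(\alpha-i\beta)^\top M(w_e+iw_{e'})=0$, so $a=0$. This proves \eqref{eq:transverse}.

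We now show by induction on $d$ that every real subspace $W\subset\HH^d$ satisfying \eqref{eq:transverse} has a basis as stated. Let $v_1,\dots,v_{2d}$ be any real basis of $W$. For $h=\alpha+\mathbf j\beta$, the complex determinant of $v_1h,\dots,v_{2d}h$ is a homogeneous polynomial of degree $2d$ in $(\alpha,\beta)\in\C^2$. It vanishes at some $h\ne0$. Splitting the coefficients of a linear relation into real and imaginary parts gives $a_1,b_1\in W$, not both zero, with $b_1h=a_1h\mathbf i$. Thus $b_1=a_1I_1$ with $I_1=h\mathbf ih^{-1}$.

The image $W'$ of $W$ in $\HH^d/a_1\HH$ has dimension at most $2d-2$, and $W'+W'I$ is the whole quotient. So this sum is direct. Apply the induction hypothesis to $W'$ and lift the resulting basis to $W$.
\end{proof}

\begin{lemma}\label{lem:barrier}
Let $W$ be as in Lemma \ref{lem:basis}, let $\Pi:\K^d\to W$ be the orthogonal projection, and let $0<\epsilon<1$. There is a smooth function $G$ on $(W\times\R)\setminus\{0\}$, homogeneous of degree $\epsilon$, such that
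\[ H_y\big[G(\Pi y,\varrho)\big]\ge|(\Pi y,\varrho)|^{\epsilon-2}\,\Id. \]
\end{lemma}
\begin{proof}
Use the coordinates $\nu_j:=(\langle a_j,y\rangle,\langle b_j,y\rangle)\in\R^2$ on $W$. With $\tau:=\epsilon/2$ and a small $\kappa>0$, put
\[ G:=\sum_{j=1}^dF_j^\tau,\qquad F_j:=|\nu_j|^2+\kappa(|\nu|^2+\varrho^2). \]
It suffices to make the Hessian positive definite on the sphere $|\nu|^2+\varrho^2=1$ and then multiply $G$ by a constant.

Let $A$ be the matrix with columns $a_j$. The Hessian equals $A\widetilde HA^*$, where $\widetilde H=\sum\partial_\alpha\partial_\beta G\;c_\alpha c_\beta^*$. Here the derivatives are taken in the $2d$ coordinates $\nu$, and the vectors $c_\alpha$ are
\[ A^{-1}a_j=e_j,\qquad A^{-1}b_j=e_jI_j+\sum_{l<j}e_lc_{lj}. \]
Replacing $(a_j,b_j)$ by $\lambda^j(a_j,b_j)$ multiplies $c_{lj}$ by $\lambda^{j-l}$. So, once $\kappa$ is fixed, the $c_{lj}$ can be made as small as we like. By compactness it is enough to treat $c_{lj}=0$.

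In that case let $\zeta\in\HH^d$ be a unit vector. Then $\zeta^*\widetilde H\zeta$ is the Laplacian of $G$ at $h=0$ after the substitution
\[ \nu_j\to\nu_j+(\langle\bar\zeta_j,h\rangle,\langle\bar\zeta_jI_j,h\rangle),\qquad h\in\HH. \]
The vectors $\bar\zeta_j$ and $\bar\zeta_jI_j$ are orthogonal and have equal length. Therefore $\Delta_hF_j\ge4|\zeta_j|^2$ and $|\nabla_hF_j|\le2|\nu_j||\zeta_j|+2\kappa$. The latter bound gives
\[ (1-\tau)|\nabla_hF_j|^2\le4(1-\tau^2)F_j|\zeta_j|^2+4\kappa^2/\tau. \]
Since $\kappa\le F_j\le2$, we obtain
\[ \Delta_hF_j^\tau=\tau F_j^{\tau-2}\big(F_j\Delta_hF_j-(1-\tau)|\nabla_hF_j|^2\big)\ge2\tau^3|\zeta_j|^2-4\kappa^\tau. \]
The sum over $j$ is at least $2\tau^3-4d\kappa^\tau$, which is positive for small $\kappa$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:slicing}}
The set of pairs $(M,w)$ with $\|M\|\le C_0$ and $w\in\mathcal W$ is compact. It therefore suffices to fix one such pair $(M_0,w_0)$ and to find $\kappa>0$ such that the estimate holds for $\|M-M_0\|<\kappa$ and $c\le\kappa/3$, with $B(w_0,\kappa)$ in place of $\mathcal W$. Constants may now depend on $M_0,w_0,\epsilon$. Let $W,\Pi,G$ be given by the two lemmas for this pair.

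Let $W_\varrho:=W\cap B(0,\varrho)$. The average of a non-negative function over $\mathcal E$ is at most $2^{3d}$ times the mean, over $b\in2\mathcal E$, of its averages over $b+W_\varrho$. Absorbing $b$ into $X$, we may assume that $\|X\|_{C^2}\le\kappa$ and replace the average over $\mathcal E$ by the average over $W_\varrho$.

For $|w-w_0|<3\kappa$, the map $(\xi,\nu)\mapsto X(\xi)+\nu+M(w)\xi$ on $\R^d\times W$ differs from the linear isomorphism $(\xi,\nu)\mapsto\nu+M_0(w_0)\xi$ by a map with Lipschitz constant $O(\kappa)$. Hence, for small $\kappa$,
\[ \Psi(\xi,\nu,w):=(X(\xi)+\nu+M(w)\xi,w) \]
is a diffeomorphism onto $\K^d\times B(w_0,3\kappa)$ with Jacobian $\sim1$. Its inverse defines smooth functions $\xi(y,w)$ and $\nu(y,w)$.

The image of $\{|\xi|,|\nu|,|w-w_0|\le\kappa\}$ lies in a set $\{|y|\le C_1\kappa,\ |w-w_0|\le\kappa\}$. Fix a cutoff $0\le\eta\le1$ that equals $1$ on this set and is supported in its double. On the support of $\eta$,
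\[ |\xi|+|\nu|\lesssim\kappa,\qquad\nabla_y\nu=\Pi+O(\kappa),\qquad|\nabla\nu|+|\nabla^2\nu|\lesssim1. \]
Put $F:=G(\nu(y,w),\varrho)$ and $a:=|(\nu,\varrho)|\lesssim\kappa$.

Fix a point of the support, at which $\xi=\xi^0$, say. We compute there in the coordinates $(y-M(w)\xi^0,w)$. This change of coordinates is a bounded real matrix of determinant $1$. In the new coordinates $\nu$ is constant along the $w$-directions through the point. So $\nabla_w\nu=0$ and $\nabla_w^2\nu=0$ there. The chain rule gives
\[ \nabla_wF=0,\qquad\nabla_w^2F=0,\qquad|\nabla_yF|+|\nabla_y\nabla_wF|\lesssim a^{\epsilon-1}. \]
By Lemma \ref{lem:barrier}, it also gives
\[ H_yF\ge\big(a^{\epsilon-2}-O(\kappa a^{\epsilon-2})-O(a^{\epsilon-1})\big)\Id\ge\tfrac12a^{\epsilon-2}\,\Id \]
if $\kappa$ is small. We now fix such a $\kappa$ and let constants depend on it. For $\zeta=(\zeta',\zeta'')\in\HH^d\times\HH^2$ it follows that
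\begin{align*}
\zeta^*H(\eta^2F)\zeta&\ge\tfrac12\eta^2a^{\epsilon-2}|\zeta'|^2-C\eta\,a^{\epsilon-1}|\zeta'||\zeta|-C|\zeta|^2\\
&\ge\tfrac14\eta^2a^{\epsilon-2}|\zeta'|^2-C'|\zeta|^2.
\end{align*}
The bounded function $\psi_0(z):=-\sum_{l=1}^n(1+|z_l|^2)^{-1/2}$ has a diagonal Hessian with entries $3(1+|z_l|^2)^{-5/2}$. Consequently $\psi:=\eta^2F+C''\psi_0$ is smooth and psh on $\K^n$ for large $C''$. It is bounded uniformly in $M$, $X$ and $\varrho$.

Consider a point $\Psi(\xi,\nu,w)$ with $|\xi|,|w-w_0|\le\kappa$ and $\nu\in W_\varrho$. In the coordinates above, $H\psi\gtrsim\varrho^{\epsilon-2}(\Id_d\oplus0)$ there, and the lower right block of $H\Phi$ is $H\Phi_{\xi,\nu}(w)$. By monotonicity and \eqref{eq:block},
\[ \D(H\psi[d],H\Phi[2])\gtrsim\varrho^{d\epsilon-2d}\det H\Phi_{\xi,\nu}(w). \]
Multiply by $\Phi_-^d$, integrate over these points, and apply Lemma \ref{lem:blocki}(i). Since $W_\varrho$ has $2d$-dimensional measure $\sim\varrho^{2d}$, this is the required estimate. \qed

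\section{Proof of Theorem \ref{thm:kakeya}}\label{sec:kakeya}
In this section constants depend only on $d$ and $\epsilon$, and the exponents $O(1)$ only on $d$. The theorem follows from its version for sets.
\begin{proposition}\label{prop:sets}
Let $M,\delta$ be as in Theorem \ref{thm:kakeya}. Let $E\subset\R^n$ and $\Omega\subset\R^d$ be contained in the balls $B(0,1/\delta)$, and let $\lambda>0$. Suppose that for each $\xi\in\Omega$ there is $x$ with $T_M\one_E(x,\xi)\ge\lambda$. Then
\[ \lambda^{n/2}|\Omega|\lesssim_\epsilon\delta^{-\epsilon}|\mathcal N_\delta(E)|. \]
\end{proposition}
\begin{proof}[Deduction of Theorem \ref{thm:kakeya}]
Let $f\ge0$ and $\|f\|_{n/2}=1$. Let $\tilde f$ be obtained by averaging $f$ on the cubes of a grid of side $\delta'=c\delta^3$. For $|\xi|\le1/\delta$, a cube that meets $\{|y-x-M(u)\xi|<\delta\}$ lies in the corresponding set with $2\delta$. Hence $\mathcal K_\delta f\lesssim\mathcal K_{2\delta}\tilde f$.

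We have $\tilde f\le\delta^{-O(1)}$, and the values of $\tilde f$ below a large power of $\delta$ contribute $O(1)$. This leaves $O(\log\frac1\delta)$ dyadic level sets $E$, each a union of cubes. For these, Proposition \ref{prop:sets} at scale $\delta'$ gives
\[ |\{|\xi|\le1/\delta:\mathcal K_{2\delta}\one_E(\xi)>\lambda\}|\lesssim\delta^{-3\epsilon}\lambda^{-n/2}|E|. \]
As $\mathcal K_{2\delta}\one_E\lesssim\delta^{-2}$ and $|E|\ge\delta^{O(1)}$, only $O(\log\frac1\delta)$ dyadic values of $\lambda$ matter. Summing proves the theorem.
\end{proof}

We turn to Proposition \ref{prop:sets}. Decreasing $\delta$ preserves its hypotheses, so we may assume that $\delta$ is small in terms of $d$ and $\epsilon<1$. We may also assume that $\Omega\neq\varnothing$ and $\lambda\ge\delta^4$, because $|\Omega|\lesssim\delta^{-d}$ and $|\mathcal N_\delta(E)|\gtrsim\delta^n$.

\subsection{The mass on each plane}
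Let $\delta_1:=c\delta^3$ with $c=c(d)$ small. Choose a maximal $4\delta_1$-separated set $\{\xi_j\}\subset\Omega$, and put $\Omega':=\bigcup_jB(\xi_j,\delta_1)$. Then $|\Omega'|\gtrsim|\Omega|$. For each $j$ there is $x_j=O(\delta^{-3})$ such that
\[ S_j:=\{u:(x_j+M(u)\xi_j,u)\in E\} \]
has measure at least $\lambda$. Using bump functions, choose a smooth $X:\R^d\to\R^d\subset\K^d$ with $X=x_j$ on $B(\xi_j,\delta_1)$ and $\|X\|_{C^2}\le\delta^{-O(1)}$.

Let $\sigma:=\delta^{C_2}$, where $C_2=C_2(d)$ will be chosen large, and let $\varphi$ be given by Lemma \ref{lem:envelope}. For $\xi\in B(\xi_j,\delta_1)$ and $b\in\K^d$ with $|b|\le\delta_1$, put
\[ \varphi_{\xi,b}(w):=\varphi(X(\xi)+b+M(w)\xi,w). \]
This function equals $-1$ within distance $2\delta_1$ of $S_j$ in $\K^2$. Let $w_l^\perp$ be the component of $w_l$ in $\R\mathbf j+\R\mathbf k$, and put
\[ \psi(w):=\sum_{l=1}^2\log(\delta_1^2+|w_l^\perp|^2). \]
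This function is psh, and $\det H\psi\sim\delta_1^{-4}$ where $|w_1^\perp|,|w_2^\perp|\le\delta_1$. The set $\{\varphi_{\xi,b}\le-2\sigma\}$ lies in $B(0,C/\sigma\delta)$, where $\psi$ has oscillation $O(\log\frac1\delta)$. Lemma \ref{lem:blocki}(i), with $k=m=2$, gives
\[ \int_{\{\varphi_{\xi,b}<-2\sigma\}}\det H\varphi_{\xi,b}\gtrsim\lambda\,(\log\tfrac1\delta)^{-2}. \]

We now dilate and truncate. Fix a smooth convex non-decreasing $\chi\ge-4$ with $\chi(a)=a$ for $a\ge-3$, and put
\[ \Phi(z):=1+\chi\big(\sigma^{-1}\varphi(z/\sigma)\big),\qquad\Phi_{\xi,b}(w):=\Phi(\sigma X(\xi)+\sigma b+M(w)\xi,w). \]
Then $\Phi$ is smooth and psh, $|\Phi|\le3$, and $\{\Phi\le0\}\subset B(0,C/\delta)$. The function $\Phi_{\xi,b}$ arises from $\varphi_{\xi,b}$ by the same dilation and truncation. The dilation preserves mass by \eqref{eq:scaling}. The truncation only alters the function on a compact subset of $\{\Phi<-1\}$, so it preserves mass by \eqref{eq:stokes}. Hence
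\begin{gather}
\int_{\{\Phi<0\}}\det H\Phi\lesssim|\mathcal N_\delta(E)|,\label{eq:upper}\\
\int(\Phi_{\xi,b})_-^d\det H\Phi_{\xi,b}\gtrsim\lambda\,(\log\tfrac1\delta)^{-2}\qquad(\xi\in\Omega',\ |b|\le\delta_1).\label{eq:lower}
\end{gather}

\subsection{Decomposition and conclusion}
Factor $P=\prod_{j=1}^d\theta_j$ into linear forms of equal norm. By \eqref{eq:product}, this norm is $O(1/\delta)$. For $|w|\le C/\delta$ let $a_j(w)$ be the least power of $2$ that is at least $\max(\|\theta_j\|_w,\delta^{6d})$. Then $a_j\lesssim\delta^{-2}$. The values of $a=(a_1,\dots,a_d)$ partition the ball into $O((\log\frac1\delta)^d)$ sets $\mathcal W_a$. Put
\[ \mu_a:=\prod_ja_j,\qquad R_a:=\Big\{u\in\R^2:\sum_j|\theta_j(u)|^2/a_j^2\le d\Big\}. \]
On $R_a$ we have $|P|\le\mu_a$. Since $M$ is normalised, $R_a$ is an ellipse with $|R_a|\le\mu_a^{2/d}$. It contains a disc of radius $\delta^{O(1)}$. So it is the image of the unit disc under some $\gamma$ with $\|\gamma^{\pm1}\|\le\delta^{-O(1)}$. For $w\in\mathcal W_a$ all the $w_e$ lie in $R_a$, and hence $|\gamma^{-1}w|\le2$.

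Call $a$ \emph{small} if $\mu_a\le(\delta^\epsilon\lambda)^{d/2}$. By \eqref{eq:scaling} and Lemma \ref{lem:blocki}(ii), a small $a$ contributes $O(|R_a|)=O(\delta^\epsilon\lambda)$ to the integral in \eqref{eq:lower}. Thus \eqref{eq:lower} remains true after all the small $\mathcal W_a$ are removed.

Suppose that $a$ is not small, so that $\mu_a\ge\delta^{5d/2}$. If $\|\theta_j\|_w\le\delta^{6d}$ for some $j$ and some $w\in\mathcal W_a$, we would have $\mu_a\lesssim\delta^{4d}$, a contradiction. So $\|\theta_j\|_w\sim a_j$ on $\mathcal W_a$. By \eqref{eq:product},
\[ \|P\|_w\sim\mu_a\sim\sup_{R_a}|P|\qquad(w\in\mathcal W_a). \]
Let $g,g',M'$ be given by Lemma \ref{lem:rescale} for $R_a$. Multiplying $g$ and $g'$ by a common scalar, we can arrange that $g'^{-1}\Omega'\subset B(0,\delta)$. The norms of $g,g'$ and their inverses are still at most $\delta^{-O(1)}$, with an exponent that does not depend on $C_2$. Put
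\begin{gather*}
\Phi'(y,w):=\Phi(gy,\gamma w),\qquad X'(\xi):=\sigma g^{-1}X(g'\xi),\\
\mathcal E:=\sigma g^{-1}\{b:|b|\le\delta_1\}.
\end{gather*}
For $C_2$ large we have $\|X'\|_{C^2}\le\delta$ and $B(0,\delta^{O(1)})\subset\mathcal E\subset B(0,\delta)$. Moreover, $\gamma^{-1}\mathcal W_a$ lies in the set $\mathcal W$ of Proposition \ref{prop:slicing} for $M'$, with $C_0=C_0(d)$.

Apply that proposition to $M',X',\mathcal E,\Phi'$ and return to the original variables. By \eqref{eq:scaling}, its left side acquires the factor $|\det g'\det\gamma|^{-1}$ and its right side the factor $|\det g\det\gamma|^{-1}$. Using \eqref{eq:upper}, we get
\[ \int_{\Omega'}\delta_1^{-3d}\int_{|b|\le\delta_1}\int_{\mathcal W_a}(\Phi_{\xi,b})_-^d\det H\Phi_{\xi,b}\,dw\,db\,d\xi\lesssim\delta^{-O(\epsilon)}\mu_a^{-1}|\mathcal N_\delta(E)|. \]
Sum over the $a$ that are not small and compare with \eqref{eq:lower}. The result is
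\[ \lambda|\Omega|\lesssim\delta^{-O(\epsilon)}\lambda^{-d/2}|\mathcal N_\delta(E)|. \]
This proves Proposition \ref{prop:sets}, and with it Theorem \ref{thm:kakeya}. \qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:global}}\label{sec:main}
Fix a normalised pencil $M$ satisfying \eqref{cond:M}, and write $T=T_M$. Constants and exponents may now depend on $M$. We will split an arbitrary configuration into almost disjoint pieces, each of which lives in a controlled range of scales after a change of variables. Theorem \ref{thm:kakeya} then applies to each piece.

\subsection{Boxes}
We identify a plane $\ell=(x,\xi)\in\R^{2d}$ with the affine map $\ell(u)=x+M(u)\xi$.
\begin{definition}
Let $L\ge2$. An \emph{$L$-box} consists of a plane $\ell_0=(x_0,\xi_0)$, a point $u_0\in\R^2$, and bodies $R\subset\R^2$ and $\Xi,Y\subset\R^d$, with measures in $[1/L,L]$, such that $M(R)\Xi\subset Y$. Its sets of points and of planes are
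\begin{align*}
\cB&:=\{(y,u):u-u_0\in R,\ y-\ell_0(u)\in2Y\},\\
\cB^*&:=\{\ell=(x,\xi):\xi-\xi_0\in\Xi,\ \ell(u_0)-\ell_0(u_0)\in Y\}.
\end{align*}
\end{definition}
Both sets are translates of bodies. If $\ell\in\cB^*$, then the graph of $\ell$ over $u_0+R$ lies in $\cB$.

\begin{lemma}\label{lem:local}
For an $L$-box, sets $E\subset L\cB$ and $F\subset L\cB^*$, and $\epsilon>0$, we have
\[ \langle T\one_E,\one_F\rangle\le C_\epsilon L^\epsilon|E|^{2/n}\|\one_F\|_{L^{n/d}(L^1)}+L^{-1}. \]
\end{lemma}
\begin{proof}
Use the coordinates $(y-\ell_0(u),u-u_0)$ for points and $(\ell(u_0)-\ell_0(u_0),\xi-\xi_0)$ for planes. Then make volume-preserving changes \eqref{eq:change} after which $R,\Xi,Y$ are comparable to balls. The new pencil is normalised and has norm at most $L^{O(1)}$. The sets $E,F$ lie in balls of radius $L_1=L^{O(1)}$ about the origin. After a rotation in $u$ we also have $|P(1,0)|\ge1$, so $|M(1,0)^\top\zeta|\ge L^{-O(1)}|\zeta|$ for $\zeta\in\R^d$.

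Let $A_\delta$ denote averaging in $x$ over balls of radius $\delta=L^{-C}$, with $C$ large. Since $A_\delta T\one_E(x,\xi)\le\mathcal K_\delta\one_E(\xi)$, Theorem \ref{thm:kakeya} bounds $\langle A_\delta T\one_E,\one_F\rangle$ by the first term in the statement.

For the remainder, let $f=\one_E$ and take Fourier transforms in the first $d$ variables:
\[ \widehat{Tf}(\zeta,\xi)=\iint\widehat f(\zeta,s,t)\,e^{2\pi i\zeta\cdot M(s,t)\xi}\,ds\,dt. \]
Apply Cauchy--Schwarz in $t$, and then Plancherel's theorem in the component of $\xi$ along $M(1,0)^\top\zeta$. This gives
\[ \int_{|\xi|\le L_1}|\widehat{Tf}(\zeta,\xi)|^2\,d\xi\le L^{O(1)}|\zeta|^{-1}\int|\widehat f(\zeta,u)|^2\,du. \]
The multiplier of $1-A_\delta$ is $O(|\delta\zeta|^{1/2})$. Hence $|\langle(1-A_\delta)Tf,\one_F\rangle|\le L^{O(1)}\delta^{1/2}\le L^{-1}$.
\end{proof}

\begin{lemma}\label{lem:adjacent}
Suppose that two $L$-boxes satisfy $|\cB_1\cap\cB_2|\ge1/L$ or $|\cB_1^*\cap\cB_2^*|\ge1/L$. Then $\cB_2\subset L^{O(1)}\cB_1$ and $\cB_2^*\subset L^{O(1)}\cB_1^*$.
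\end{lemma}
\begin{proof}
We index the data of the boxes by $1$ and $2$. Write $Z\prec Z'$ if the set or point $Z$ lies in $L^{O(1)}Z'$.

In the first case, \eqref{eq:engulf} gives $\cB_1\prec\cB_2\prec\cB_1$. In particular $u_1+R_1\prec u_2+R_2$. Let $\ell=(x,\xi)\in\cB_2^*$. Then $(\ell-\ell_1)(u_2+R_2)\prec Y_1$. As $\ell-\ell_1$ is affine, also $(\ell-\ell_1)(u_1+R_1)\prec Y_1$. Thus $\ell(u_1)-\ell_1(u_1)\prec Y_1$ and $M(R_1)(\xi-\xi_1)\prec Y_1$. Choose $v\in R_1$ with $|P(v)|\ge L^{-d/2}$. By \eqref{eq:engulf}, $Y_1\prec M(v)\Xi_1$, and so $\xi-\xi_1\prec\Xi_1$. Hence $\cB_2^*\prec\cB_1^*$.

In the second case, \eqref{eq:engulf} gives $\cB_1^*\prec\cB_2^*\prec\cB_1^*$. Looking at directions, we get $\Xi_1\prec\Xi_2$ and $\xi_2-\xi_1\prec\Xi_1$. Evaluating the planes of $\cB_2^*$ at $u_1$, we get
\[ \ell_2(u_1)-\ell_1(u_1)\prec Y_1,\qquad Y_2+M(u_1-u_2)\Xi_2\prec Y_1. \]
So the body $Q:=R_1+R_2+[-1,1](u_1-u_2)$ satisfies $M(Q)\Xi_1\prec Y_1$. Comparing volumes gives $\sup_Q|P|\le L^{O(1)}$. Since $M$ is normalised, $|Q|\le L^{O(1)}$, and $Q\prec R_1$ by \eqref{eq:engulf}. If $(y,u)\in\cB_2$, then $u-u_1\in Q$ and
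\[ y-\ell_1(u)=(y-\ell_2(u))+(\ell_2-\ell_1)(u_1)+M(u-u_1)(\xi_2-\xi_1)\prec Y_1. \]
Hence $\cB_2\prec\cB_1$.
\end{proof}

\subsection{Refinements and quasi-extremals}
An \emph{incidence} is a pair $(\ell,u)\in\R^{2d+2}$. Its plane is $\ell$ and its point is $(\ell(u),u)$. It \emph{lies in a box} if its point is in $\cB$ and its plane is in $\cB^*$. The fibre of a set of incidences over a plane is a set of $u$'s, and its fibre over a point is a set of $\xi$'s. Integrating the measures of the fibres of either kind gives the measure of the set. The incidences with point in $E$ and plane in $F$ have measure $\langle T\one_E,\one_F\rangle$.

In this subsection $K\ge2$, and we assume that
\begin{equation}\label{eq:setting}
|E|=1,\qquad F\subset\R^d\times\Omega,\qquad|\Omega|\le K,\qquad1\le T\one_E\le2\text{ on }F.
\end{equation}
Since $\int T\one_E(x,\xi)\,dx=1$, each slice $F_\xi=\{x:(x,\xi)\in F\}$ has measure at most $1$. In particular $|F|\le K$.

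\begin{lemma}\label{lem:quasi}
Let $\cI$ be a set of incidences with points in $E$ and planes in $F$, with $|\cI|\ge1/K$. Then a subset of $\cI$ of measure at least $K^{-O(1)}$ lies in a single $K^{O(1)}$-box.
\end{lemma}
\begin{proof}
We first describe a refinement. Given $\mathcal J\subset\cI$ of positive measure, alternately delete all fibres over planes and all fibres over points that have measure less than the fixed threshold $|\mathcal J|/4K$. Continue indefinitely. Each fibre is deleted at most once, so the total loss is at most $(|E|+|F|)|\mathcal J|/4K\le|\mathcal J|/2$. Fibres have finite measure, so in the limit every non-empty fibre has measure at least $|\mathcal J|/4K$.

\emph{Step 1: localising $u$.} Replace $\cI$ by its refinement. Let $g(u)$ be the measure of the slice at $u$ of its set of points. Then $\int g\le1$. The incidences with a given $u$ have measure at least $g(u)/4K^2$ and at most $|F|$, so $g\le4K^3$.

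Consider the triples $(\ell,u,u')$ with $(\ell,u),(\ell,u')\in\cI$. By Cauchy--Schwarz they have measure at least $1/4K^3$. Apply Proposition \ref{prop:cross} below, with $J=1$, to the indicator of the fibre over each plane. It shows that the triples with $|P(u-u')|\le a^{d/2}$ have measure $O(Ka^{1/2})$. This is at most $1/16K^3$ for some $a=K^{-O(1)}$.

The map $\ell\mapsto(\ell(u),\ell(u'))$ has Jacobian $|P(u-u')|$. So the triples with given $u,u'$ have measure at most $g(u)g(u')/|P(u-u')|$. In particular, those with $|P(u-u')|>16K^3$ have total measure at most $1/16K^3$. It follows that
\[ \iint_{|P(u-u')|\le16K^3}g(u)g(u')\,du\,du'\ge K^{-O(1)}. \]
Now apply Proposition \ref{prop:cross} to $g$, with $J$ a large multiple of $\log K$. We obtain a parallelogram $u_0+R$, with $1\le|R|\le K^{O(1)}$, on which $g$ has integral at least $K^{-O(1)}$. The incidences with $u\in u_0+R$ then have measure at least $K^{-O(1)}$. Replace $\cI$ by the refinement of this set. All its non-empty fibres have measure at least $K^{-O(1)}$.

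\emph{Step 2: localising the planes.} Fix a plane $\ell_0=(x_0,\xi_0)$ of $\cI$. Given $(u_1,\xi_1,\dots,u_{d+1},\xi_{d+1})$, let $\ell_j$ be the plane with direction $\xi_j$ such that $\ell_j(u_j)=\ell_{j-1}(u_j)$. Call the sequence a \emph{chain} if all $(\ell_{j-1},u_j)$ and $(\ell_j,u_j)$ belong to $\cI$. Chains form a subset of $((u_0+R)\times\Omega)^{d+1}$ of measure at least $K^{-O(1)}$. So there is a set $\mathcal G\subset\Omega^{d+1}$ of measure at least $K^{-O(1)}$, each element of which is completed to a chain by a set of $(u_j)$ of measure at least $K^{-O(1)}$.

Put $\eta_j:=\xi_j-\xi_{j-1}$, so that $\det(\eta_1,\dots,\eta_d)=\det(\xi_1-\xi_0,\dots,\xi_d-\xi_0)$. By Proposition \ref{prop:det} below, we may assume that this determinant is at least $K^{-O(1)}$ in absolute value on $\mathcal G$. Fix $\xi_1,\dots,\xi_d$ so that the set $\Omega_1$ of $\xi_{d+1}$ completing them to an element of $\mathcal G$ has measure at least $K^{-O(1)}$. Let $Z_k:=\sum_{j\le k}M(R)\eta_j$. Then $Z_d$ is a body with
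\[ |Z_d|\ge\sup_R|P|\cdot|\det(\eta_1,\dots,\eta_d)|\ge K^{-O(1)}. \]

Let $\xi_{d+1}\in\Omega_1$. The formula
\[ \ell_{d+1}(u_0)-\ell_0(u_0)=\sum_{j=1}^{d+1}M(u_0-u_j)\eta_j \]
defines a linear map from $R^{d+1}$ onto $Z_{d+1}$. The volume of a body is comparable to the volume of a projection times that of the largest fibre of the projection. So a subset of $R^{d+1}$ of relative measure $\kappa$ has an image of relative measure $\gtrsim\kappa$. Therefore the $x$ for which $\ell=(x,\xi_{d+1})$ is a plane of $\cI$ with $\ell(u_0)-\ell_0(u_0)\in Z_{d+1}$ have measure at least $K^{-O(1)}|Z_{d+1}|$.

These $x$ lie in a slice of $F$, so $|Z_{d+1}|\le K^{O(1)}$. By \eqref{eq:engulf}, $Z_{d+1}\subset Y:=K^CZ_d$, with $C$ independent of $\xi_{d+1}$. Let $\Xi:=\{\eta:M(R)\eta\subset Y\}$. It contains $\Omega_1-\xi_0$, and $|\Xi|\le|Y|/\sup_R|P|$. So $\ell_0,u_0,R,\Xi,Y$ form a $K^{O(1)}$-box. We have shown that the planes of $\cI$ in $\cB^*$ have measure at least $K^{-O(1)}$. Their fibres lie in the box and have measure at least $K^{-O(1)}$.
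\end{proof}

\begin{proposition}\label{prop:scale}
Assume \eqref{eq:setting} and $|F|\ge1/K$. There is a set $E'\subset E$, covered by the point sets of at most $K^{O(1)}$ many $K^{O(1)}$-boxes, such that for every $\epsilon>0$
\[ |F|\le2|E'||\Omega|,\qquad|F|\lesssim_\epsilon K^\epsilon|E'|^{2/n}\|\one_F\|_{L^{n/d}(L^1)}. \]
\end{proposition}
\begin{proof}
The set of all incidences between $E$ and $F$ has measure between $|F|$ and $2K$. Repeated use of Lemma \ref{lem:quasi}, with $2K$ for $K$, gives disjoint subsets $\cI_1,\dots,\cI_m$ of total measure at least $|F|/2$. Each has measure at least $K^{-O(1)}$ and lies in a $K^{O(1)}$-box $(\cB_i,\cB_i^*)$. In particular $m\le K^{O(1)}$. Put $E':=E\cap\bigcup_i\cB_i$. Fibres over points lie in $\Omega$, so the first inequality holds.

Let $0<\epsilon<1$ and $L:=K^{C}$, with $C$ large. Form a graph on $\{1,\dots,m\}$ by joining $i$ and $j$ when the hypothesis of Lemma \ref{lem:adjacent} holds. Give the vertex $i$ the weight $|\cI_i|$. We use the standard ball-growing decomposition of a graph. Pick a vertex. The total weight is at most $K^{O(1)}$ times its weight. So there is $k=O(1/\epsilon)$ such that the ball of radius $k+1$ around it weighs at most $K^\epsilon$ times the ball of radius $k$. Call the smaller ball a \emph{cluster}, delete the larger one, and repeat in the remaining graph. No edge joins two different clusters, and the clusters have total weight at least $K^{-\epsilon}|F|/2$.

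For a cluster $\mathcal C$, let $E_{\mathcal C}$ consist of the points of $E$ that lie in some $\cB_i$ with $i\in\mathcal C$ and in no $\cB_j$ from another cluster. Define $F_{\mathcal C}\subset F$ in the same way, using the $\cB_i^*$. The points shared by different clusters have measure at most $m^2/L$, and so do the shared planes. They account for incidences of measure at most $(K+2)m^2/L$, which is at most $K^{-\epsilon}|F|/4$ if $C$ is large. Hence
\[ \tfrac14K^{-\epsilon}|F|\le\sum_{\mathcal C}\langle T\one_{E_{\mathcal C}},\one_{F_{\mathcal C}}\rangle. \]

Let $i$ be the centre of $\mathcal C$. Applying Lemma \ref{lem:adjacent} along paths gives $E_{\mathcal C}\subset L'\cB_i$ and $F_{\mathcal C}\subset L'\cB_i^*$, where $L'=K^{O(1/\epsilon)}$. We may take $L'\ge\max(L,8mK^2)$. Apply Lemma \ref{lem:local} with $L'$ and with an exponent $\epsilon'$ so small that $L'^{\epsilon'}\le K^\epsilon$. The error terms add up to at most $K^{-\epsilon}|F|/8$. The $E_{\mathcal C}$ are disjoint, as are the $F_{\mathcal C}$, so H\"older's inequality gives
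\[ |F|\lesssim_\epsilon K^{2\epsilon}\sum_{\mathcal C}|E_{\mathcal C}|^{2/n}\|\one_{F_{\mathcal C}}\|_{L^{n/d}(L^1)}\le K^{2\epsilon}|E'|^{2/n}\|\one_F\|_{L^{n/d}(L^1)}. \qedhere \]
\end{proof}

\subsection{Summation over scales and conclusion}
Let $|E|=1$, and restrict $\xi$ to a large ball; no constant will depend on this ball. For dyadic $\lambda>0$ put
\[ \beta_\lambda(\xi):=|\{x:\lambda\le T\one_E(x,\xi)<2\lambda\}|\le1/\lambda. \]
For dyadic $N\ge1$ put $\Omega_{\lambda,N}:=\{\xi:1/2N<\lambda\beta_\lambda(\xi)\le1/N\}$. We claim that
\begin{equation}\label{eq:sum}
\sum_\lambda\lambda^{n/2}|\Omega_{\lambda,N}|\lesssim_\epsilon N^\epsilon.
\end{equation}

Fix $N$, write $\omega_\lambda:=\lambda^{n/2}|\Omega_{\lambda,N}|$, and for $K\geq2$ let $\Lambda_K:=\{\lambda:2N/K\le\omega_\lambda\le K\}$. For $\lambda\in\Lambda_K$, consider the planes with $\xi\in\Omega_{\lambda,N}$ and $\lambda\le T\one_E<2\lambda$. Rescale by
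\[ (x,y,\xi,u)\mapsto(\lambda^{1/d}x,\ \lambda^{1/d}y,\ \lambda^{1/d+1/2}\xi,\ \lambda^{-1/2}u). \]
This preserves $M$ and $|E|$. It puts us in the situation \eqref{eq:setting}, with $|\Omega|=\omega_\lambda$ and with the slices of $F$ over $\Omega$ of measure between $1/2N$ and $1/N$. In particular $|F|\ge1/K$. Apply Proposition \ref{prop:scale} and scale back. We obtain $E_\lambda\subset E$ with
\[ |E_\lambda|\ge1/4N\ge1/2K^2,\qquad\omega_\lambda\lesssim_\epsilon K^\epsilon|E_\lambda|. \]

The covering by boxes shows that the projection of $E_\lambda$ to the $u$-plane has measure at most $K^{O(1)}\lambda$. It also shows that the slices of $E_\lambda$ at fixed $u$ have measure at most $K^{O(1)}/\lambda$. Therefore
\[ |E_\lambda\cap E_{\lambda'}|\le K^{O(1)}\lambda/\lambda'\qquad(\lambda,\lambda'\in\Lambda_K). \]
Split $\Lambda_K$ into $O(\log K)$ families, in each of which consecutive ratios exceed a large power of $K$. Within a family, at least half of each $E_\lambda$ meets none of the others. So $\sum_{\Lambda_K}|E_\lambda|\lesssim\log K$, and consequently
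\begin{equation}\label{eq:two}
\sum_{\lambda\in\Lambda_K}\omega_\lambda\lesssim_\epsilon K^\epsilon,\qquad\#\Lambda_K\lesssim N\log K.
\end{equation}

If $\omega_\lambda\ge2N$, the first bound with $K=\omega_\lambda$ gives $\omega_\lambda\lesssim1$. So all the $\omega_\lambda$ are at most $K_0:=CN^2$. The scales in $\Lambda_{K_0}$ contribute $O(N^{2\epsilon})$ to \eqref{eq:sum}. Any other scale with $\omega_\lambda>0$ lies in $\Lambda_{2K}\setminus\Lambda_K$ for some $K=2^jK_0$ with $j\geq 0$, and then $\omega_\lambda<2N/K$. By the second bound in \eqref{eq:two}, these scales contribute $\lesssim\sum_KN^2K^{-1}\log K\lesssim\log2N$. This proves \eqref{eq:sum}.

\begin{proof}[Proof of Theorem \ref{thm:global}]
First let $(d+4)/2<r<\infty$ and $q=q_r$. Then $q<r$ and $q(1-1/r)=n/2$. For $|E|=1$ we have
\[ \|T\one_E(\cdot,\xi)\|_{L^r}^q\lesssim\sum_\lambda\big(\lambda^r\beta_\lambda(\xi)\big)^{q/r}\le\sum_NN^{-q/r}\sum_\lambda\lambda^{n/2}\one_{\Omega_{\lambda,N}}(\xi). \]
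By \eqref{eq:sum} with $\epsilon<q/r$, the integral in $\xi$ is $O(1)$. Dilating $x,y,\xi$ by a common factor, we get $\|T\one_E\|_{L^{q_r}(L^r)}\lesssim|E|^{1/p_r}$ for all $E$ of finite measure. Thus $T$ maps the Lorentz space $L^{p_r,1}$ to $L^{q_r}(L^r)$.

We interpolate between two such estimates, with $r_0<r<r_1$. The theorem of Lions and Peetre \cite{LP} states that
\[ (L^{q_0}(A_0),L^{q_1}(A_1))_{\vartheta,q}=L^q\big((A_0,A_1)_{\vartheta,q}\big),\qquad\frac1q=\frac{1-\vartheta}{q_0}+\frac\vartheta{q_1}, \]
for a Banach couple $(A_0,A_1)$ and $1\le q_0,q_1<\infty$. It gives $T:L^{p_r,q}\to L^q(L^{r,q})$. Since $p_r\le q\le r$, we have $L^{p_r}\subset L^{p_r,q}$ and $L^{r,q}\subset L^r$, and the strong estimate follows.

The case $r=1$ is Fubini's theorem. The remaining values of $r$ follow by complex interpolation of mixed-norm spaces \cite{BP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $r<\infty$]
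Necessity was recalled in the introduction, so assume \eqref{eq:necessary}. Minkowski's inequality gives $\|\mathcal Tf\|_{L^\infty(L^r)}\lesssim\|f\|_{L^r}$. As $f$ has bounded support and $\xi$ is bounded, this covers $p\ge r$. For $p_r\le p\le r$, interpolate this bound with Theorem \ref{thm:global}, using $|\mathcal Tf|\le T_M|f|$. We obtain \eqref{eq:mixed} with $1/q=1/p-1/r$. H\"older's inequality gives the smaller values of $q$.
\end{proof}

\section{Sublevel set estimates}\label{sec:sublevel}
It remains to prove the two estimates used in Lemma \ref{lem:quasi}. When $P$ has a real root of multiplicity $d/2$, its sublevel sets have infinite area. The first estimate is a bilinear substitute for a bound on that area.
\begin{proposition}\label{prop:cross}
Assume \eqref{cond:M}. Let $g\ge0$ on $\R^2$ with $\int g\le2$, and let $a>0$ and $J\ge1$. Let $m_a$ be the supremum of the integrals of $g$ over parallelograms of area $a$. Then
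\[ \Big(\iint_{|P(u-u')|\le a^{d/2}}g(u)g(u')\,du\,du'\Big)^2\lesssim_PJm_a+2^{-J}a\|g\|_\infty. \]
\end{proposition}
\begin{proof}
By scaling we may take $a=1$. At each $v\in\R^2$, every root satisfies $|\theta(v)|\gtrsim|v|$, with the possible exception of one real root. If $|v|$ is large and $|P(v)|\le1$, there must be such an exception. If its multiplicity is $k\le d/2$, then $|\theta(v)|^k|v|^{d-k}\lesssim1$, and so $|\theta(v)|\lesssim1/|v|$. Thus $\{|P|\le1\}$ is covered by a ball together with the sets
\[ Z_j:=\{v:2^j\le|v|<2^{j+1},\ |\theta(v)|\le C2^{-j}\},\qquad j\ge0, \]
taken over the real roots $\theta$. The ball contributes $O(m_1^2)=O(m_1)$. By Cauchy--Schwarz in $u$, a given root contributes at most
\[ 2\sum_{j,k}\iiint g(u)g(u')g(u'')\,\one_{Z_j}(u-u')\one_{Z_k}(u-u'')\,du\,du'\,du''. \]

Each $Z_k$ is covered by $O(1)$ parallelograms of unit area, and the $Z_j$ are disjoint. Integrating first in $u''$, we see that the terms with $|j-k|\le J+2$ add up to $O(Jm_1)$.

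If $k>j+J+2$, then $|u'-u''|\sim2^k$. So $u'$ and $u''$ determine $k$ up to $O(1)$ choices. They also confine $u$ to the intersection of a disc of radius $2^{j+1}$ and a strip of width $O(2^{-k})$, which has area $O(2^{j-k})$. These terms add up to $O(2^{-J}\|g\|_\infty)$. The terms with $j>k+J+2$ are symmetric.
\end{proof}

The second estimate is known; see \cite{Christ84,Gressman11}. We recall the argument.
\begin{proposition}\label{prop:det}
If $\Omega\subset\R^d$ has measure at most $K$, then for every $a>0$
\[ |\{(\eta_1,\dots,\eta_d)\in\Omega^d:|\det(\eta_1,\dots,\eta_d)|\le aK\}|\lesssim_da^{1/2}K^d. \]
\end{proposition}
\begin{proof}
We may assume $|\Omega|=K$. Fix a direction and the components of the $\eta_j$ orthogonal to it. The determinant is then a linear form in the $d$ remaining components. The Brascamp--Lieb--Luttinger inequality \cite{BLL} says that the integral of a product of non-negative functions of linear forms does not decrease under symmetric decreasing rearrangement. Hence Steiner symmetrisation of $\Omega$ does not decrease the measure in question. A suitable sequence of symmetrisations converges in measure to a centred ball. For a ball, the claim follows by scaling from the local integrability of $|\det|^{-1/2}$.
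\end{proof}

\section{Flat surfaces and counterexamples}\label{sec:flat}
\subsection{The case $r=\infty$}
For $p=\infty$ the estimate is trivial. To exclude $p<\infty$ we use a construction in the manner of E.\@ Sawyer \cite{Sawyer} and L.\@ Wisewell \cite{Wisewell}, which works for every pencil.

Choose $u_k\in[-1,1]^2$ with $|u_{k+1}-u_k|\to0$, such that every point of the square is a limit point of the sequence. Fix a small $c>0$. To each sequence of digits $\varepsilon_k\in\{0,1\}^d$ attach the plane
\[ \xi=c\sum_{k\ge1}2^{-k}\varepsilon_k,\qquad x=-c\sum_{k\ge1}2^{-k}M(u_k)\varepsilon_k. \]
Every $\xi\in[0,c]^d$ occurs. The union $Z$ of the graphs of these planes over $[-1,1]^2$ is compact. Its slice at $u$ consists of the sums $c\sum_k2^{-k}M(u-u_k)\varepsilon_k$. For each $j$, this slice is covered by $2^{dj}$ balls of radius
\[ O\Big(2^{-j}\big(|u-u_j|+\sup_{k\ge j}|u_{k+1}-u_k|\big)\Big). \]
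Letting $u_j\to u$ along a subsequence shows that the slice is null. So $|Z|=0$.

Let $f$ be the indicator of $\mathcal N_\delta(Z)\cap(\R^d\times[-1,1]^2)$. Then $\|\mathcal Tf(\cdot,\xi)\|_\infty=4$ for all $\xi\in[0,c]^d$, while $\|f\|_p\to0$ as $\delta\to0$. This completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Proof of Theorem \ref{thm:flat}}
The root $\theta$ can be taken real, because its conjugate has the same multiplicity $m_*>d/2$. Choose a real linear form $\theta'$ that is not a root, and put
\[ \widetilde M(u):=M(u)\oplus\theta'(u)\,\Id_{2m_*-d}. \]
This is a symmetric pencil of size $2m_*$, and its roots have multiplicity at most $m_*$. It therefore comes from a well-curved surface, with an operator $\widetilde{\mathcal T}$. Let $\tilde f(y,y',u):=f(y,u)\one_{\{|y'|\le C\}}$, with $C$ large. Then $\widetilde{\mathcal T}\tilde f(x,x',\xi,\xi')=\mathcal Tf(x,\xi)$ for $|x'|\le1$. Theorem \ref{thm:main}, with $2m_*$ in place of $d$, gives the stated estimates.

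For the negative statements, let $R\subset[-1,1]^2$ and $\Xi,Y\subset\R^d$ be bodies with $M(R)\Xi\subset Y$, where $\Xi$ and $Y$ lie in a small fixed ball. Then $\mathcal T\one_{2Y\times R}\ge|R|$ on $Y\times\Xi$. So \eqref{eq:mixed} implies
\begin{equation}\label{eq:test}
|R|^{1-1/p}|\Xi|^{1/q}\lesssim|Y|^{1/p-1/r}.
\end{equation}

Let $R$ be the ellipse with semi-axes $1$ and $\delta$ whose major axis lies along $\ker\theta$. Then $\sup_R|P|\sim\delta^{m_*}$. With $g,g'$ from Lemma \ref{lem:rescale}, let $\Xi$ be the image under $g'$ of a very small ball, and let $Y$ be the image under $g$ of a ball $C$ times larger. Then $|Y|\sim\delta^{m_*}|\Xi|$. If $1/q=1/p-1/r$, then \eqref{eq:test} forces
\[ 1-\frac1p\ge m_*\Big(\frac1p-\frac1r\Big), \]
which is the first inequality of the theorem.

If $\dim\ker M(v)=m_*$, keep the same $R$ but let $\Xi$ be a fixed small ball. Let $Y$ be the $O(\delta)$-neighbourhood of $M(v)\Xi$, where $v\in\ker\theta$ is a unit vector. Then $|Y|\sim\delta^{m_*}$, and the same inequality follows for every $q$.

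Finally, suppose that $P\equiv0$. By \cite[Section 7.2]{DMV} there are subspaces $V,V'\subset\R^d$ with $\dim V'<\dim V$ and $M(u)V\subset V'$ for all $u$. Take $R=[-1,1]^2$. Let $\Xi$ and $Y$ be the $\delta$- and $O(\delta)$-neighbourhoods of suitable small balls in $V$ and $V'$. Then $|Y|/|\Xi|\to0$ as $\delta\to0$. So \eqref{eq:test} fails whenever $1/q=1/p-1/r>0$. \qed

\begin{thebibliography}{99}
\bibitem{Alesker} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. 127 (2003), 1--35.
\bibitem{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976), 1--44.
\bibitem{BP} A. Benedek and R. Panzone, \emph{The spaces $L^P$, with mixed norm}, Duke Math. J. 28 (1961), 301--324.
\bibitem{Blocki} Z. B\l ocki, \emph{Estimates for the complex Monge--Amp\`ere operator}, Bull. Polish Acad. Sci. Math. 41 (1993), 151--157.
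\bibitem{BLL} H. J. Brascamp, E. H. Lieb and J. M. Luttinger, \emph{A general rearrangement inequality for multiple integrals}, J. Funct. Anal. 17 (1974), 227--237.
\bibitem{Christ84} M. Christ, \emph{Estimates for the $k$-plane transform}, Indiana Univ. Math. J. 33 (1984), 891--910.
\bibitem{Christ98} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Int. Math. Res. Not. (1998), no. 19, 1033--1048.
\bibitem{ChristQ} M. Christ, \emph{Quasiextremals for a Radon-like transform}, preprint, 2011.
\bibitem{DMV} S. Dendrinos, A. Mustata and M. Vitturi, \emph{A restricted $2$-plane transform related to Fourier restriction for surfaces of codimension $2$}, arXiv:2209.15530.
\bibitem{Drury} S. W. Drury, \emph{$L^p$ estimates for the X-ray transform}, Illinois J. Math. 27 (1983), 125--129.
\bibitem{EE} J. S. Ellenberg and D. Erman, \emph{Furstenberg sets and Furstenberg schemes over finite fields}, Algebra Number Theory 10 (2016), 1415--1436.
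\bibitem{Gressman11} P. T. Gressman, \emph{On multilinear determinant functionals}, Proc. Amer. Math. Soc. 139 (2011), 2473--2484.
\bibitem{Gressman19} P. T. Gressman, \emph{On the Oberlin affine curvature condition}, Duke Math. J. 168 (2019), 2075--2126.
\bibitem{Gressman23} P. T. Gressman, \emph{Local curvature of maximally nondegenerate Radon-like transforms}, arXiv:2303.03325.
\bibitem{Gressman24} P. T. Gressman, \emph{Generalized sublevel estimates for form-valued functions and related results for Radon-like transforms}, arXiv:2407.18860.
\bibitem{LPSW} C.-K. Lai, Y. Pang, R. Sethi and C. Wang, \emph{The Kakeya problem for codimension-two planes in $\R^n$}, arXiv:2610.10603.
\bibitem{LP} J.-L. Lions and J. Peetre, \emph{Sur une classe d'espaces d'interpolation}, Publ. Math. IH\'ES 19 (1964), 5--68.
\bibitem{Lu} P. Lu, \emph{Mixed-norm estimates for directional operators and rough singular integrals with variable kernels}, arXiv:2612.46930.
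\bibitem{OpenAI} OpenAI, \emph{The Kakeya maximal conjecture in three dimensions}, preprint, 2026, github.com/openai/math.
\bibitem{Rogers} K. M. Rogers, \emph{On a planar variant of the Kakeya problem}, Math. Res. Lett. 13 (2006), 199--213.
\bibitem{Sawyer} E. Sawyer, \emph{Families of plane curves having translates in a set of measure zero}, Mathematika 34 (1987), 69--76.
\bibitem{WanWang} D. Wan and W. Wang, \emph{On quaternionic Monge--Amp\`ere operator, closed positive currents and Lelong--Jensen type formula on quaternionic space}, arXiv:1401.5291.
\bibitem{WangZahl} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.
\bibitem{XWang} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective}, arXiv:2611.30274.
\bibitem{Wisewell} L. Wisewell, \emph{Families of surfaces lying in a null set}, Mathematika 51 (2004), 155--162.
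\end{thebibliography}

\end{document}
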